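\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{conj}[prop]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The essential spectral gap for convex obstacles]{The essential spectral gap for almost every configuration of convex obstacles, and the billiard flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Dirichlet or Neumann Laplacian outside three or more smooth strictly convex obstacles in $\R^d$, $d\geq 2$, which satisfy the no-eclipse condition. Let $\gamma$ be the escape rate of the billiard flow. The analog of the Jakobson--Naud conjecture predicts that the resonances $\lambda$ satisfy
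\[
 \limsup_{\Rea\lambda\to\infty}\Ima\lambda=-\gamma/2 .
\]
We prove this equality for almost every configuration of obstacles, in every dimension and for both boundary conditions. The resonances are the parameters for which a weighted transfer operator of the billiard has a $1$-eigenfunction. We expand powers and traces of this operator over words of logarithmic length, and show that a random smooth change of the obstacles makes the terms almost orthogonal.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

This article concerns the rate at which waves of high frequency leave a chaotic billiard. Let $d\geq2$ and $J\geq3$. Let $D_1,\ldots,D_J\subset\R^d$ be compact convex bodies with smooth boundaries of positive curvature which satisfy the \emph{no-eclipse condition}
\begin{equation}\label{eclipse}
 D_k\cap\operatorname{conv}(D_i\cup D_j)=\emptyset\qquad\text{for } k\notin\{i,j\}.
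\end{equation}
We call such a configuration \emph{admissible}. Let $\Delta$ be the Dirichlet or Neumann Laplacian outside $D=\bigcup D_j$. The cut-off resolvent of $-\Delta-\lambda^2$ continues meromorphically from $\Ima\lambda>0$ to the half-plane $\Rea\lambda>0$. Its poles are the \emph{resonances}, and they have negative imaginary part. The \emph{escape rate} of the billiard flow is
\[
 \gamma=\sup\Big\{s\in\R\ \Big|\ \sum_w\frac{e^{sS_w}}{|\det(1-P_w)|}<\infty\Big\},
\]
where $w$ runs over the periodic billiard trajectories, $S_w$ is the length and $P_w$ is the linearized Poincar\'e map. It is the negative of the pressure of the unstable Jacobian, and $\gamma>0$ by \cite{BR}.

The closest earlier results are the following.
\begin{itemize}
\item Ikawa \cite{Ik1} obtained a strip with only finitely many resonances under a pressure condition; see also \cite{GR,NZ}. Its width is the abscissa of convergence of the series above with $|\det(1-P_w)|^{1/2}$ in the denominator. This number is smaller than $\gamma/2$ and need not be positive. Petkov and Stoyanov \cite{PS1} widened the strip by an unspecified amount, under additional hypotheses if $d\geq3$.
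\item For $d=2$, Vacossin \cite{Va} showed that some such strip always exists, using the fractal uncertainty principle of \cite{BD}. Its existence in all dimensions is part of a conjecture of Zworski \cite{Zw}.
\item The modified Lax--Phillips conjecture \cite{Ik2} asserts that some strip contains infinitely many resonances. For Dirichlet conditions, Chaubet and Petkov \cite{CP} proved it for analytic obstacles; see \cite{Pe} for the smooth case. Their argument does not locate the strip.
\item On a convex cocompact hyperbolic surface one has $\gamma=1-\delta$, with $\delta$ the dimension of the limit set. Jakobson and Naud \cite{JN} conjectured that the essential spectral gap is exactly $\gamma/2$, and proved that it is at most $\gamma/2+\delta^2$. The value $\gamma/2$ also appears for random covers of large degree at bounded frequency \cite{MN}.
\end{itemize}
Faure and Weich \cite{FW} formulated the corresponding conjecture for generic open partially expanding maps. For obstacles, the line $\Ima\lambda=-\gamma/2$ was singled out numerically in \cite{LSZ}, and the conjecture reads as follows.

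\begin{conj}\label{conj}
For typical admissible configurations, the resonances satisfy $\limsup_{\Rea\lambda\to\infty}\Ima\lambda=-\gamma/2$.
\end{conj}

We prove this conjecture, with ``typical'' understood in the sense of prevalence \cite{HSY}. Let $\Sigma$ be the disjoint union of $J$ copies of the unit sphere in $\R^d$, with the chordal distance on each copy and infinite distance between copies. A configuration is described by the support functions of its bodies, hence by one function $h\in C^\infty(\Sigma)$. The admissible $h$ form an open set.

For $\ell\in\N$ choose a maximal $e^{-\ell}$-separated set $\{z_\alpha\mid\alpha\in I_\ell\}$ in $\Sigma$. Fix a smooth function $0\leq\psi\leq1$ which equals $1$ on $[0,2]$ and $0$ on $[3,\infty]$. Put $\psi_\alpha(z)=\psi(e^\ell\dist(z,z_\alpha))$ for $\alpha\in I_\ell$, and
\[
 v_\omega=\sum_{\ell\in\N}e^{-\ell^2}\sum_{\alpha\in I_\ell}\omega_\alpha\psi_\alpha .
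\]
Here the $\omega_\alpha$ are independent random variables with a common density in $C_c^\infty(-1,1)$. The $\ell$-th term, called \emph{level} $\ell$, has $C^k$-norm $O(e^{-\ell^2+k\ell})$. Thus $v_\omega$ ranges over a compact subset of $C^\infty(\Sigma)$.

\begin{thm}\label{main}
Let $h_0\in C^\infty(\Sigma)$. For almost every $\omega$ for which $h_0+v_\omega$ is admissible, the Dirichlet resonances and the Neumann resonances of this configuration have the following properties for every $\eps>0$.
\begin{enumerate}[{\rm (i)}]
\item Only finitely many satisfy $\Rea\lambda\geq1$ and $\Ima\lambda\geq-\gamma/2+\eps$.
\item For every sufficiently large $T$, at least one satisfies $T\leq\Rea\lambda\leq16T$ and $\Ima\lambda\geq-\gamma/2-\eps$.
\end{enumerate}
\end{thm}

In particular, the equality in Conjecture~\ref{conj} holds on a dense set of configurations. Almost every configuration has a spectral gap without any pressure condition, and satisfies the modified Lax--Phillips conjecture with the optimal strip. The theorem makes no assertion about an individually prescribed configuration.

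The setup of the proof resembles Pohl's treatment \cite{Po} of billiards in hyperbolic triangles. There, the Neumann and Dirichlet problems are governed by transfer operators of the billiard flow in which each reflection has weight $+1$ or $-1$. Their powers and traces are expanded over words, and an exact count of the words coding a given orbit evaluates the Fredholm determinants. We work with the multiple scattering operator of \cite{Ge,NSZ}. The new step is a count of the words that a random perturbation cannot tell apart.

Several ideas are borrowed. WKB expansions for arbitrary logarithmic times come from \cite{An,NZ}. Playing a mean square of orbit sums against a zero-free region is the method of \cite{JN}. That orthogonality of the orbits would give $\gamma/2$ is the heuristic in \cite{FW}, and random roof functions were used to decorrelate periodic orbits in \cite{Go}. Perturbing an obstacle near one reflection point is a standard device of \cite{PS2}.

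Sections~\ref{prelims} and \ref{transfer} collect what we need on billiard paths and transfer operators. Section~\ref{strategy} explains the strategy and proves the orthogonality estimate. Parts (i) and (ii) of Theorem~\ref{main} are proved in Sections~\ref{upper} and \ref{lower}. Section~\ref{conclusion} contains some remarks.

We write $a\asymp b$ if $c\leq a/b\leq C$, where $c,C>0$ denote constants which may change from line to line.

\section{Preliminaries on billiard paths and their weights}\label{prelims}

Let $h$ range over a compact convex set $\mc H\subset C^\infty(\Sigma)$ of admissible functions. The constants in this section are uniform on $\mc H$. We identify $\partial D$ with $\Sigma$ by the outer unit normal $\nu$. The point with normal $z$ is $\nabla h(z)+h(z)z$, and on each obstacle the two distances are comparable.

A \emph{word} of length $|w|=n\geq1$ is a sequence $w=(j_0,\ldots,j_n)$ in $\{1,\ldots,J\}$ with $j_{k-1}\neq j_k$. Given endpoints $x_0=y\in\partial D_{j_0}$ and $x_n=x\in\partial D_{j_n}$, its \emph{path} is the shortest broken line $x_0,\ldots,x_n$ with $x_k\in D_{j_k}$. We denote its length by $S_w(x,y)$. For a \emph{closed word} we require $j_0=j_n$, minimize also over $x_0=x_n$, and write $S_w$. Closed words and their paths are extended periodically. The vertices over which one minimizes are called \emph{free}.

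Let $e_-$ and $e_+$ be the unit directions of two consecutive segments. By \eqref{eclipse} there is $c_0>0$ such that, wherever the three vertices lie in their bodies,
\begin{equation}\label{turn}
 |e_+-e_-|\geq2c_0 .
\end{equation}
The length is a convex function of the vertices, with partial gradient $e_--e_+$. Hence each free vertex of a minimizer lies on $\partial D$ and obeys the reflection law
\[
 e_+-e_-=2\cos\theta_k\,\nu(x_k),\qquad \cos\theta_k\geq c_0 .
\]
By strict convexity the minimizer is unique. Conversely, a broken line obeying this law is the minimizer. Thus closed words code the periodic billiard trajectories.

Let $H$ be the Hessian of the length in the free vertices, restricted to $\partial D$. It is the sum of a nonnegative form and of the second fundamental forms multiplied by $2\cos\theta_k$. So $c\leq H\leq C$. As $H$ couples only neighboring vertices, the Neumann series shows that the blocks of $H^{-1}$ decay exponentially away from the diagonal.

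\begin{lemma}\label{geometry}
There is $\beta\in(0,1)$ with the following properties. For two paths $(x_k)$ and $(x_k')$ put $\delta_k=|x_k-x_k'|$.
\begin{enumerate}[{\rm (i)}]
\item The derivatives of any given order of the vertices, with respect to the endpoints and to $h$ (in directions from a bounded subset of $C^\infty$), are bounded independently of the word.
\item If the paths have the same symbols at the positions $a,\ldots,b$, then
\[
 \delta_k\leq C(\beta^{k-a}\delta_a+\beta^{b-k}\delta_b)\qquad(a\leq k\leq b).
\]
\item If the vertices $k-1,k,k+1$ of both paths are free and $\delta_{k-1}+\delta_k\leq c$, then $x_{k+1}$ and $x_{k+1}'$ lie on the same obstacle and $\delta_{k+1}\leq C(\delta_{k-1}+\delta_k)$.
\item If $v$ vanishes near the endpoints, or the word is closed, then the derivative of $S_w$ in the direction $v$ is $-2\sum\cos\theta_k\,v(x_k)$, summed over the free vertices.
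\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $H^{-1}$ is bounded for the supremum norm. Repeated differentiation of the reflection law therefore gives (i). The first derivative of $x_k$ with respect to an endpoint decays exponentially in the distance from that endpoint. Integrating this bound for the subpath from $a$ to $b$ gives (ii).

In (iii) the two outgoing rays differ by $O(\delta_{k-1}+\delta_k)$. The first one enters its next obstacle uniformly transversally, so the second one enters it nearby. By \eqref{eclipse} it meets no other obstacle.

For (iv), note that by stationarity only the normal displacement $v(x_k)$ of the boundary contributes.
\end{proof}

We assign to a path the \emph{amplitude}
\[
 A_w=(\det H)^{-1/2}\prod_{x_k\text{ free}}\cos\theta_k\ \prod_{k=1}^n|x_k-x_{k-1}|^{-(d-1)/2}.
\]
For closed words, Hill's formula \cite{BT} states that $A_w=|\det(1-P_w)|^{-1/2}$. We put $W_w=A_w^2e^{\gamma S_w}$ and
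\[
 Z_n(s)=\sum_{|w|=n}\sup_{x,y}A_w(x,y)^2e^{sS_w(x,y)} .
\]

\begin{lemma}\label{weights}
\begin{enumerate}[{\rm (i)}]
\item We have $Z_n(s)\leq Ce^{-c(\gamma-s)n}$ for $s\leq\gamma$. For $n\geq2$, the sum of $W_w$ over the closed words of length $n$ is $\asymp1$.
\item If $h$ is changed by $v$ within $\mc H$, then the vertices and $\gamma$ change by $O(\|v\|_{C^3})$, and $S_w$ and $\log A_w$ change by $O(n\|v\|_{C^3})$.
\item Give the closed words of length $n$ probabilities proportional to $W_w$. Given all symbols outside a block of $k$ consecutive positions, each possible filling of the block has conditional probability at least $c_k>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On symmetric matrices with spectrum in $[c,C]$, the function $\log\det$ is Lipschitz for the trace norm, uniformly in the size. Removing the couplings at one vertex preserves this class and is a change of bounded trace norm. By Lemma~\ref{geometry}(ii) it follows that $S_w$ and $\log A_w$ change by $O(1)$ when the endpoints are moved or the word is closed up. It also follows that they are additive under concatenation up to $O(1)$. This gives (iii).

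Since $J\geq3$, any two symbols can be joined through one intermediate symbol. Hence $Z_{n+m}(s)\asymp Z_n(s)Z_m(s)$, and the corresponding sum over closed words is $\asymp Z_n(s)$. Therefore $Z_n(s)\asymp e^{nP(s)}$ for some function $P$. As $S_w\asymp n$, its difference quotients lie between two positive constants, and its zero is $\gamma$. This proves (i).

The bounds on the vertices, on $S_w$ and on $\log A_w$ in (ii) follow by differentiation. They imply the bound for $P$, and hence for $\gamma$.
\end{proof}

\section{The billiard flow, transfer operators, and resonances}\label{transfer}

In this section $h\in\mc H$ is fixed, $\lambda$ lies in a fixed horizontal strip, and $t=\Rea\lambda$ is large. Unless stated otherwise, constants may depend on $h$ and on the strip.

\subsection{Transfer operators for Dirichlet and Neumann conditions}

Let $\mc B_j$ be the operator of taking the value (Dirichlet) or the normal derivative (Neumann) on $\partial D_j$. Let $\mc P_j(\lambda)f$ be the outgoing solution $u$ of $(\Delta+\lambda^2)u=0$ outside the single obstacle $D_j$ with $\mc B_ju=f$. The \emph{transfer operator} on $L^2(\partial D)$ is
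\[
 (\mc L^\pm_\lambda f)_i=-\sum_{j\neq i}\mc B_i\mc P_j(\lambda)f_j ,
\]
where $+$ stands for Neumann and $-$ for Dirichlet. For a chord from $y\in\partial D_j$ to $x\in\partial D_i$ put
\[
 \cos\theta_y=\nu(y)\cdot\frac{x-y}{|x-y|},\qquad \cos\theta_x=\nu(x)\cdot\frac{y-x}{|x-y|}.
\]
We use the following known facts about scattering by one strictly convex body.

\begin{thm}[\cite{MS,Vai,Ge,NSZ}]\label{kernel}
In any horizontal strip and for large $t$, the operator $\mc L^\pm_\lambda$ is holomorphic in $\lambda$, and its kernel has these properties.
\begin{enumerate}[{\rm (i)}]
\item It is smooth, and each of its derivatives is bounded by a power of $t$.
\item Its semiclassical wavefront set, for the parameter $1/t$ and including fiber infinity, is contained in $\{(x,y,d|x-y|)\mid\cos\theta_y\geq0\}$.
\item On compact subsets of $\{\cos\theta_y>0\}$ it has an asymptotic expansion
\[
 \Big(\frac{\lambda}{2\pi i}\Big)^{(d-1)/2}e^{i\lambda|x-y|}\sum_{k\geq0}\lambda^{-k}a^\pm_k(x,y).
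\]
Each $a_k^\pm$ is a smooth function of finite jets of $\partial D$ at $x$ and $y$, and
\[
 a_0^+=\cos\theta_x\,|x-y|^{-(d-1)/2},\qquad a_0^-=-\cos\theta_y\,|x-y|^{-(d-1)/2}.
\]
\end{enumerate}
\end{thm}

The Dirichlet case is treated in the appendix of \cite{Ge} and in \cite[Section~6]{NSZ}. We recall how the statement arises for either condition. The kernel of $\mc P_j$ is $\partial_{\nu(y)}G_j$ or $-G_j$, where $G_j$ is the outgoing Green function outside $D_j$. Generalized rays outside $D_j$ are lines with at most one reflection, so $D_j$ is nontrapping. By Vainberg's theorem \cite{Vai} (see also \cite[Section~4.6]{DZ}), $G_j$ is then, in strips and up to a smooth $O(t^{-\infty})$ term, the Fourier--Laplace transform of the wave kernel cut off at a fixed large time. The singularities of the wave kernel lie on generalized rays \cite{MS}. This yields (i) and (ii). At a transversal reflection, $G_j$ is the free Green function plus the reflected wave of geometrical optics. The transport equations and the boundary condition determine the jets of the latter on $\partial D_j$, which yields (iii).

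From now on we omit $\pm$ and $\lambda$ where possible. By (i), the trace norm $\|\mc L\|_1$ is at most a power of $t$.

\begin{lemma}\label{resonances}
For large $t$, the parameter $\lambda$ is a resonance if and only if $\mc L_\lambda$ has a $1$-eigenfunction, that is, if and only if $\det(1-\mc L_\lambda)=0$.
\end{lemma}

\begin{proof}
The resonances are the parameters for which the homogeneous exterior problem has a nonzero outgoing solution $u$ \cite[Chapter~4]{DZ}. Green's formula writes such a solution as $\sum u_j$, with $u_j$ outgoing outside $D_j$. Then $f_j=\mc B_ju_j$ defines a $1$-eigenfunction.

Conversely, if $f=\mc Lf$, then $u=\sum\mc P_jf_j$ solves the homogeneous problem. If $u=0$, then each $\mc P_jf_j$ extends across $D_j$ to an outgoing solution on all of $\R^d$. Such a solution vanishes, so $f=0$.
\end{proof}

\subsection{Removal of tangential chords}

Let $\chi$ be smooth, equal to $0$ on $(-\infty,c_0/4]$ and to $1$ on $[c_0/2,\infty)$. Let $\mc M$ be the operator whose kernel is that of $\mc L$ multiplied by $\chi(\cos\theta_x)\chi(\cos\theta_y)$.

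On the support of this cutoff, the mixed Hessian of $|x-y|$ is nondegenerate. H\"ormander's $L^2$ estimate \cite{Ho2} and Theorem~\ref{kernel}(iii) give $\|\mc M\|\leq\mu$ for some constant $\mu>0$. On a line $\Ima\lambda=B>0$ they give $\|\mc M\|\leq C(1+B)^Ce^{-cB}+o(1)$ as $t\to\infty$, with $c,C$ independent of $B$. We fix $B$ so that we can take $\mu=\frac14$ on this line.

\begin{lemma}\label{cutoff}
Uniformly in $n\in\N$ we have $\|\mc L^n\|_1\leq t^C(2\mu)^n$ and
\[
 \|\mc L^{n+2}-\mc L\mc M^n\mc L\|_1=O(t^{-\infty})(2\mu)^n .
\]
For $n\geq4$ we have $\Tr\mc L^n=\Tr\mc M^n+O(t^{-\infty})(2\mu)^n$.
\end{lemma}

\begin{proof}
Suppose that two chords from Theorem~\ref{kernel}(ii) compose at a point. Then their directions $e_-,e_+$ have the same tangential part there, and $e_+\cdot\nu\geq0$. By \eqref{turn} they obey the reflection law with $\cos\theta\geq c_0$. So the cutoff equals $1$ near the middle one of any three composable chords. The calculus of wavefront sets gives
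\begin{equation}\label{middle}
 \|X(\mc L-\mc M)Y\|_1=O(t^{-\infty})\qquad\text{for }X,Y\in\{\mc L,\mc M\}.
\end{equation}
We have
\[
 \mc L^{n+2}-\mc L\mc M^n\mc L=\sum_{k=0}^{n-1}\big[\mc L\mc M^k(\mc L-\mc M)\mc L\big]\mc L^{n-1-k},
\]
and the bracket has trace norm $O(t^{-\infty})\mu^k$. The first two claims follow together by induction on $n$. For the third, use $\Tr(\mc L\mc M^{n-2}\mc L)=\Tr(\mc M^{n-4}\mc M\mc L^2\mc M)$ and apply \eqref{middle} twice.
\end{proof}

\subsection{Expansion over words}

\begin{prop}\label{expansion}
For $k\geq0$ there are coefficients $b_{w,k}(x,y)$ for words, and $b_{w,k}$ for closed words, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item They and their derivatives of any given order, in the sense of Lemma~\ref{geometry}(i), are bounded by $C|w|^CA_w$, uniformly on $\mc H$. Here $C$ depends on $k$ and on the order. For closed words, $b_{w,0}=(\pm1)^{|w|}A_w$.
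\item Put $b_w=\sum_{k<N}\lambda^{-k}b_{w,k}$ and
\[
 \mc K_{n,N}(\lambda;x,y)=\lambda^{\frac{d-1}2}\sum_{|w|=n}e^{i\lambda S_w(x,y)}b_w(x,y),\qquad
 \mc T_{n,N}(\lambda)=\sum_{\substack{|w|=n\\ \text{closed}}}e^{i\lambda S_w}b_w .
\]
Given $h$, the strip and $K,Q>0$, the following holds for every sufficiently large $N$. For $2\leq n\leq K\log t$, the kernel of $\mc M^n$ is $\mc K_{n,N}+O(t^{-Q})$, and $\Tr\mc M^n=\mc T_{n,N}+O(t^{-Q})$.
\end{enumerate}
\end{prop}

\begin{proof}
The contribution of $w$ is an oscillatory integral over its free vertices, with the length as phase. On the support of the cutoffs, stationarity is the reflection law. So the path of $w$ is the only possible critical point. The cutoffs at its free vertices equal $1$ nearby.

Define $b_{w,k}$ by the stationary phase formula at this point \cite[Theorem~7.7.5]{Ho1}. As $H>0$, the leading coefficient for a closed word is $(\pm1)^{|w|}A_w$. Any coefficient, and any derivative of it, is $(\det H)^{-1/2}$ times a sum of $O(|w|^C)$ terms. Each term is the product of the symbols $a_0^\pm$ along the path, with a bounded number of factors altered, times a bounded number of entries of $H^{-1}$ and derivatives of the phase and of the vertices. All $|a_0^\pm|$ are bounded below, except possibly on the first and last segment. Together with Lemma~\ref{geometry}(i), this proves (i).

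To control the remainder we integrate over one vertex at a time. Appending a symbol to $w$ leads to the phase
\[
 f(x')=|x-x'|+S_w(x',y),
\]
whose derivatives are bounded independently of $w$. It extends to a convex function on the body containing $x'$, with gradient $e_--e_+$. Let $x_*$ be its minimum point, and let $\xi$ be the tangential part of the gradient at a point $x'$ in the support of the cutoff. There $e_+\cdot\nu\geq c_0/4$. If $|\xi|$ is small, then \eqref{turn} forces $(e_--e_+)\cdot\nu\leq-c$, and so
\[
 0\geq f(x_*)-f(x')\geq\nabla f(x')\cdot(x_*-x')\geq c|x_*-x'|^2-|\xi|\,|x_*-x'| .
\]
Hence $|\xi|\geq c|x'-x_*|$ on the support, and stationary phase in $x'$ holds with constants independent of $w$.

By uniqueness of asymptotic expansions, this integration produces the coefficients of the extended word. Using (i) and summing over the at most $J^{n+1}$ words, we find that $\mc M$ maps $\mc K_{n,N}(\cdot,y)$ to $\mc K_{n+1,N}(\cdot,y)$, up to a uniform error
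\[
 C_N\,n^{C_N}\,C^n\,t^{C-N},
\]
where $C$ does not depend on $N$. Each further application of $\mc M$ multiplies the $L^2$-norm of an error by at most $\mu$. The last one passes from $L^2$ to $L^\infty$ at the cost of $t^{d}$. Since $(C\mu)^n$ is at most a fixed power of $t$, the claim on the kernel follows for large $N$.

The trace requires one more integration, with the convex phase $S_w(x,x)$. The same argument applies to it.
\end{proof}

\section{Strategy of the proof of Theorem~\ref{main}}\label{strategy}

The sums in Proposition~\ref{expansion} are explicit, and their terms are controlled uniformly in $h$. We estimate them almost surely, and then apply Section~\ref{transfer} to each configuration separately. We take $n$ of size $K\log t$ with $K$ large, so that fixed powers of $t$ are negligible against exponentials in $n$. At frequency $t$ we use only one level of $v_\omega$.

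\subsubsection*{Reduction to a compact family}
Restrict the variables of the levels up to some $\ell_0$ to closed intervals with rational endpoints, and let all other variables range over $[-1,1]$. The set of $\omega$ with $h_0+v_\omega$ admissible is covered by countably many such boxes in which every configuration is admissible. We fix one of them, and let $\mc H$ be the corresponding compact convex family.

\subsubsection*{The level attached to a frequency}
From now on $t$ is a large power of $2$, and all words have length $O(\log t)$. Put
\[
 \ell=\lfloor(\log t)^{1/3}\rfloor,\qquad r=e^{-\ell}.
\]
Then $e^{-\ell^2}=t^{-o(1)}$ and $\ell/\log\log t\to\infty$. Let $\E_\ell$ denote expectation over the variables of level $\ell$, with all others fixed. A superscript $\circ$ means that the variables of level $\ell$ are set to zero. By Lemma~\ref{weights}(ii), varying them moves each vertex by $o(r)$, and
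\begin{equation}\label{frozen}
 S_w=S_w^\circ+o(1),\qquad A_w=(1+o(1))A_w^\circ,\qquad \gamma=\gamma^\circ+o(1/\log t).
\end{equation}

\subsubsection*{Linked paths}
Let $V(w)\subset\Sigma$ be the set of vertices of the path of $w$ in the configuration $h^\circ$, endpoints included. We call two finite subsets of $\Sigma$ \emph{linked} if each lies in the $5r$-neighborhood of the other. Two words are linked if their vertex sets are. Below, the words are either all closed or all have the same given endpoints.

\begin{lemma}\label{count}
Let $Y\subset\Sigma$ have $O(\log t)$ points. At most $t^{o(1)}$ words of length $O(\log t)$ have $V(w)$ in the $5r$-neighborhood of $Y$.
\end{lemma}

\begin{proof}
Suppose that two paths have consecutive free vertices within $5r$ of the same two points of $Y$. By Lemma~\ref{geometry}(iii), their next $\lfloor c\ell\rfloor$ free vertices carry the same symbols. So a word of length $n$ is determined by $O(1+n/\ell)$ points of $Y$. This leaves $\exp O(\log t\cdot\log\log t/\ell)=t^{o(1)}$ possibilities.
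\end{proof}

\begin{lemma}\label{separate}
Let $\partial_\alpha=\partial/\partial\omega_\alpha$.
\begin{enumerate}[{\rm (i)}]
\item Consider two finite families of words such that the unions of their vertex sets are not linked. Then there is $\alpha\in I_\ell$ with the following property, for all values of the variables of level $\ell$. On one family $\partial_\alpha S_w=0$. On the other $\partial_\alpha S_w\leq0$, with $\partial_\alpha S_w\leq-ce^{-\ell^2}$ for some fixed member.
\item Let $\alpha\in I_\ell$. Suppose that $\Phi$ is real, $|\partial_\alpha\Phi|\geq t^{3/4}$ on the support of $b$, and
\[
 |\partial_\alpha^{k+1}\Phi|\leq t(\log t)^{C_k},\qquad |\partial_\alpha^kb|\leq t^{C+k/4}(\log t)^{C_k}\qquad(k\geq0).
\]
Then $\E_\ell[e^{i\Phi}b]=O(t^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One family has a vertex $z$ at distance more than $5r$ from all vertices of the other. Common endpoints belong to both sets, so $z$ is free. Choose $z_\alpha$ within $r$ of $z$. The vertices move by $o(r)$. Hence $\psi_\alpha$ remains $1$ at $z$ and vanishes near all vertices of the other family. Now use Lemma~\ref{geometry}(iv) and $\psi_\alpha\geq0$.

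(ii) Integrate by parts in $\omega_\alpha$. Each step gains a factor $t^{-1/2+o(1)}$.
\end{proof}

\begin{prop}\label{meansquare}
Let $t/2\leq\Rea\lambda\leq3t$ with $\Ima\lambda$ bounded. Let $F=\sum_wg_we^{i\lambda S_w}$ be a sum over a set of words of length $O(\log t)$ which does not depend on the variables of level $\ell$. Suppose that $|\partial_\alpha^kg_w|\leq t^C(\log t)^{C_k}$ for all $k\geq0$ and $\alpha\in I_\ell$. Then
\[
 \E_\ell|F|^2\leq t^{o(1)}\sum_w\E_\ell|g_we^{i\lambda S_w}|^2+O(t^{-\infty}).
\]
\end{prop}

\begin{proof}
Expand the square. The number of pairs $(w,w')$ is bounded by a power of $t$. For a pair which is not linked, apply Lemma~\ref{separate} with $\Phi=(S_w-S_{w'})\Rea\lambda$. For linked pairs use $2|ab|\leq|a|^2+|b|^2$ and Lemma~\ref{count}.
\end{proof}

\subsubsection*{The difference between the two parts of the theorem}
For part (i) it suffices that each word has few linked partners, since their interference is bounded trivially. For part (ii) we must exclude cancellation among linked words, whose weights $(\pm1)^{|w|}$ may have opposite signs. There we determine the linked partners of most closed words exactly.

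\section{The resonance-free strip}\label{upper}

\begin{prop}\label{HS}
Almost surely the following holds for all $K,N,Q\in\N$ and all rational $0<\sigma<\sigma'$. For all large $t$ and $n=\lfloor K\log t\rfloor$,
\[
 \|\mc K_{n,N}(\lambda)\|^2_{L^2(\Sigma\times\Sigma)}\leq t^{d+1}Z_n(2\sigma')+t^{-Q}
\]
whenever $t\leq\Rea\lambda\leq2t$ and $-\sigma\leq\Ima\lambda\leq0$.
\end{prop}

\begin{proof}
Let $\mc R$ be the rectangle $[t/2,3t]+i[-\sigma',1]$. By Propositions~\ref{expansion}(i) and \ref{meansquare} and by \eqref{frozen},
\[
 \E_\ell\int_{\mc R}\|\mc K_{n,N}(\lambda)\|_{L^2}^2\,d^2\lambda\leq t^{d+o(1)}Z_n^\circ(2\sigma')+O(t^{-\infty}).
\]
By Markov's inequality, the integral exceeds $t^{1/2}$ times this bound with probability at most $t^{-1/2}$. These probabilities are summable over the powers of $2$, so the Borel--Cantelli lemma applies. The integrand is subharmonic in $\lambda$, and $Z_n^\circ\asymp Z_n$. The mean value inequality gives the claim.
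\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Fix $\omega$ as in Proposition~\ref{HS}, and rationals $0<\sigma<\sigma'<\gamma/2$. Let $t\leq\Rea\lambda\leq2t$, $-\sigma\leq\Ima\lambda\leq0$ and $n=\lfloor K\log t\rfloor$. Lemmas~\ref{weights}(i) and \ref{cutoff} and Propositions~\ref{expansion}(ii) and \ref{HS} give, for large $N$ and $t$,
\[
 \|\mc L_\lambda^{n+2}\|\leq t^{C}\big(e^{-c(\gamma-2\sigma')n}+t^{-Q/2}\big).
\]
Here $c$ and $C$ do not depend on $K$, $Q$ or $N$. For large $K$ and $Q$ the right-hand side tends to $0$. Then $\mc L_\lambda$ has no $1$-eigenfunction, and by Lemma~\ref{resonances} the parameter $\lambda$ is not a resonance. Since $\sigma$ can be arbitrarily close to $\gamma/2$, the claim follows.
\end{proof}

\section{Resonances near the line $\Ima\lambda=-\gamma/2$}\label{lower}

Throughout this section all words are closed, and $n=\lfloor K\log t\rfloor$ with $K\in\N$.

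\subsection{Words which are determined by their vertices}

In this subsection all paths and weights refer to $h^\circ$. We fix constants $L$, $\eta$, $N_0$ and $\kappa$, in this order. The integer $L$ is large, as specified in the proof of Proposition~\ref{good}. A \emph{marker} is the string $3\,(12)^{N_0}\,3$ or its reverse. If it occupies the positions $0,\ldots,2N_0+1$, we call the sets of positions $[1,8L+1]$ and $[2N_0-8L,2N_0]$ its \emph{zones}.

\begin{lemma}\label{marker}
There is $\eta>0$ such that, for all sufficiently large $N_0$, the vertices in any zone have pairwise distances at least $\eta$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the second zone. Suppose that $i<i'$ lie in it and $|x_i-x_{i'}|<\eta$. The two points lie on the same obstacle, so the $N_0$ symbols preceding $i$ and $i'$ agree. Lemma~\ref{geometry}(ii) gives $|x_{i-1}-x_{i'-1}|\leq C(\eta+\beta^{N_0})$. If $\eta$ and $\beta^{N_0}$ are small in terms of $L$, then by Lemma~\ref{geometry}(iii) the $8L+1$ symbols following $i$ and $i'$ agree as well. This is false, because the symbol $3$ is reached earlier from $i'$.
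\end{proof}

Put $m=\lfloor\kappa\ell\rfloor$, with $\kappa>0$ so small that $m$ iterations of Lemma~\ref{geometry}(iii) enlarge distances by a factor at most $r^{-1/4}$. We call a word of length $n$ with vertices $x_i$, $i\in\mathbb Z/n\mathbb Z$, \emph{good} if it satisfies three conditions.
\begin{enumerate}[(G1)]
\item Every block of $m$ consecutive symbols contains a marker.
\item If $|x_i-x_j|\leq\sqrt r$, then $i$ and $j$ have cyclic distance less than $L$.
\item If $x_i,x_j,x_k$ are within $\sqrt r$ of three consecutive vertices of some closed path, respectively, then $i,j,k$ lie in an arc of length less than $2L$.
\end{enumerate}
Let $\mc G$ be the set of good words.

\begin{prop}\label{good}
For large $t$ we have $\sum_{w\in\mc G}W_w^\circ\geq c$.
\end{prop}

\begin{proof}
By Lemma~\ref{weights}(i) it suffices to show that a word is good with probability tending to $1$, for the distribution in Lemma~\ref{weights}(iii).

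Given all other symbols, a block of length $2$ has at least two fillings, and a block of length $2N_0+4$ has a filling which contains a marker. Split a block of length $m$ into such sub-blocks and apply Lemma~\ref{weights}(iii) successively. It follows that the block contains no marker with probability at most $Ce^{-cm}$. It also follows that, given the symbols outside the block, any one filling has probability at most $Ce^{-cm}$. In particular, (G1) fails with probability at most $Cne^{-cm}$.

Fix a triple of indices which lies in no arc of length less than $2L$. Cut the cycle at the largest gap between them. They then lie in an interval of length at most $2n/3$. One of the two extreme indices, say $p$, has distance at least $L$ from the other two. After reversing time if necessary, the other two lie in $[p-2n/3,p-L]$.

Suppose that two words agree outside $(p,p+m]$, and that both violate (G3) for this triple. Let $\delta_k$ be the distances between their vertices. For each of the other two indices $q$, Lemma~\ref{geometry}(ii) gives
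\[
 \delta_q\leq C(\beta^L\delta_p+\beta^{n/4}).
\]
Now compare the two triples of consecutive vertices which witness the violations. They lie on the same obstacles. By Lemma~\ref{geometry}(ii) and (iii), each of the three distances between them is at most $C$ times the sum of the other two. Hence
\[
 \delta_p\leq C(\beta^L\delta_p+\beta^{n/4}+\sqrt r).
\]
We choose $L$ with $C\beta^L\leq\frac12$. Then $\delta_p\leq C\sqrt r$, and Lemma~\ref{geometry}(ii) gives $\delta_{p-1}\leq C\sqrt r$. By the choice of $\kappa$, the two words agree on $(p,p+m]$ too.

Thus, given the symbols outside this block, at most one filling violates (G3) for the triple. The same argument applies to a pair of indices in (G2). So a word fails to be good with probability $O(n^3e^{-cm})$. This tends to $0$ because $\ell/\log n\to\infty$.
\end{proof}

\begin{prop}\label{rigid}
Let $t$ be large, $w\in\mc G$, and let $w'$ be a closed word linked with $w$. Then $w'$ is a cyclic shift of a power of $w$ or of its reverse. If also $|S^\circ_{w'}-S^\circ_w|\leq1$, then this power is the first.
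\end{prop}

\begin{proof}
Let $(x_i)$ and $(y_l)$ be the paths of $w$ and $w'$. Choose indices $\iota(l)$ with $|y_l-x_{\iota(l)}|\leq r'$, where $r'=Cr$. By (G3) we can lift them to integers with $|\iota(l+1)-\iota(l)|<2L$.

We first find a segment which the two paths nearly share. Let a marker of $w$ occupy the positions $0,\ldots,2N_0+1$. As the words are linked, we may arrange that $\iota(0)=N_0$. For the same reason $w'$ visits $D_3$. So there is a first $l>0$ for which $j=\iota(l)$ is not in $[4L+1,2N_0-4L]$. After reversing $w$ if necessary, we have $2N_0-4L<j<2N_0-2L$. Moreover $l\geq(N_0-4L)/(2L)$.

The vertices $y_0,\ldots,y_l$ alternate between $D_1$ and $D_2$, and so do $x_1,\ldots,x_j$. Hence $y_l$ and $x_j$ are preceded by the same $\min(l,j-1)$ symbols. If $N_0$ is large, Lemma~\ref{geometry}(ii) gives $|y_{l-1}-x_{j-1}|<\eta/2$. Both $\iota(l-1)$ and $j-1$ lie in the zone, so Lemma~\ref{marker} forces $\iota(l-1)=j-1$. We have obtained
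\begin{equation}\label{sync}
 |y_{l-1}-x_{j-1}|\leq r',\qquad |y_l-x_j|\leq r'.
\end{equation}

Next we show that \eqref{sync} propagates. By the choice of $\kappa$, it implies $|y_{l+k}-x_{j+k}|\leq\frac12\sqrt r$ for $0\leq k\leq m$. By (G1) there is $2\leq k\leq m$ such that $j+k-1$ and $j+k$ lie in a zone, at distance at least $L$ from its ends. By (G2), the index $\iota(l+k)$ lies in the same zone modulo $n$. By Lemma~\ref{marker} it equals $j+k$ modulo $n$. The same holds for $k-1$. So \eqref{sync} holds with $(l+k,j+k)$ in place of $(l,j)$.

By induction, the two periodic symbol sequences agree from some point on, and hence everywhere. The word $w$ is not a proper power, by (G2). This proves the first claim. The second follows from $S_w^\circ\geq cn$.
\end{proof}

\subsection{Correlation with the traces}

Put $c_w=A_w^\circ e^{\gamma^\circ S_w^\circ}$, and define the entire functions
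\[
 G(\lambda)=\sum_{w\in\mc G}c_we^{-i\lambda S_w},\qquad
 \varphi(\lambda)=\frac1{\sqrt\pi\,t^{9/10}}\exp\Big(-\frac{(\lambda-3t/2)^2}{t^{9/5}}\Big).
\]
The set $\mc G$ and the numbers $c_w$ do not depend on the variables of level $\ell$, while $S_w$ does. For $K',N\in\N$ let
\[
 X=\sum_{4\leq k\leq K'n}\frac1k\int_t^{2t}\mc T_{k,N}(\lambda)G(\lambda)\varphi(\lambda)\,d\lambda .
\]

\begin{prop}\label{correlation}
Almost surely the following holds for all $K,K',N,Q\in\N$ and all rational $\sigma>0$. For all large $t$ we have $|X|\geq c/n$ and
\begin{equation}\label{Gbound}
 \int_t^{2t}|G(\lambda-i\sigma)|^2\,d\lambda\leq t^2\sum_{w\in\mc G}W_w^\circ e^{(\gamma^\circ-2\sigma)S_w^\circ}+t^{-Q}.
\end{equation}
\end{prop}

\begin{proof}
The bound \eqref{Gbound} follows from Proposition~\ref{meansquare}, applied to the complex conjugate of $G$, and from the Borel--Cantelli lemma, as in Section~\ref{upper}.

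The number $X$ is a sum, over $w\in\mc G$ and closed words $w'$, of the terms
\[
 \frac{c_w}{|w'|}\int_t^{2t}e^{i\lambda(S_{w'}-S_w)}b_{w'}(\lambda)\varphi(\lambda)\,d\lambda .
\]
Integration by parts in $\lambda$ shows that the pairs with $|S^\circ_{w'}-S^\circ_w|>1$ contribute $O(t^{-\infty})$. We keep only the other pairs. They satisfy
\begin{equation}\label{size}
 |c_wb_{w'}|\leq C(W_w^\circ W_{w'}^\circ)^{1/2}.
\end{equation}

If such a pair is linked, Proposition~\ref{rigid} gives $|w'|=n$, $S_{w'}=S_w$ and $A_{w'}=A_w$. Its term is therefore $(\pm1)^n(1+o(1))W_w^\circ/n$. The sign is the same for all these terms, and the pairs $w'=w$ are among them. By Proposition~\ref{good}, their sum has modulus at least $c/n$.

Let $X'$ be the sum over the remaining pairs, which are not linked. We claim that
\begin{equation}\label{off}
 \E_\ell|X'|^2\leq t^{-1/10}.
\end{equation}
Then almost surely $|X'|\leq t^{-1/40}$ for all large $t$, which completes the proof.

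Expanding the square gives a sum over quadruples $(w_1,w_1',w_2,w_2')$ of integrals in $\lambda_1,\lambda_2\in[t,2t]$, with phase
\[
 \Phi=\lambda_1(S_{w_1'}-S_{w_1})-\lambda_2(S_{w_2'}-S_{w_2}).
\]
If $V(w_1')\cup V(w_2)$ and $V(w_1)\cup V(w_2')$ are not linked, Lemma~\ref{separate}(i) provides $\alpha$ with $|\partial_\alpha\Phi|\geq cte^{-\ell^2}$. By Lemma~\ref{separate}(ii), these quadruples contribute $O(t^{-\infty})$.

Consider any other quadruple. As $w_1$ and $w_1'$ are not linked, there is $\alpha$ with
\[
 |\partial_\alpha(S_{w_1'}-S_{w_1})|\geq ce^{-\ell^2}=t^{-o(1)} .
\]
Split the integrand by a smooth cutoff in $t^{-3/4}\partial_\alpha\Phi$. The part supported in $|\partial_\alpha\Phi|\geq t^{3/4}$ is $O(t^{-\infty})$, by Lemma~\ref{separate}(ii). The other part is supported in $|\partial_\alpha\Phi|\leq2t^{3/4}$. For fixed $\omega$ and $\lambda_2$, this confines $\lambda_1$ to an interval of length $t^{3/4+o(1)}$. The integral of $\varphi$ over that interval is at most $t^{-3/20+o(1)}$. By \eqref{size}, the quadruple contributes at most
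\[
 t^{-3/20+o(1)}\big(W^\circ_{w_1'}W^\circ_{w_2}+W^\circ_{w_1}W^\circ_{w_2'}\big)+O(t^{-\infty}).
\]
By Lemma~\ref{count}, each of the pairs $(w_1',w_2)$ and $(w_1,w_2')$ determines the other up to $t^{o(1)}$ choices. By Lemma~\ref{weights}(i), the total weight $W^\circ$ of the closed words of length at most $K'n$ is $O(\log t)$. This proves \eqref{off}.
\end{proof}

\subsection{Zeros of the Fredholm determinant}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Fix $\omega$ as in Proposition~\ref{correlation}, and rationals $\gamma/2<\sigma<\sigma'$. It suffices to show that, for every large power $t$ of $2$, there is a resonance with $t/2<\Rea\lambda<4t$ and $\Ima\lambda>-\sigma'$. Suppose that this fails for arbitrarily large $t$, and consider these $t$ only.

Let $B$ be as in Section~\ref{transfer}. By Lemma~\ref{resonances}, the function $\det(1-\mc L_\lambda)$ has no zeros in the rectangle $(t/2,4t)+i(-\sigma',B+1)$. There $\log|\det(1-\mc L_\lambda)|\leq\|\mc L_\lambda\|_1\leq t^C$. On the line $\Ima\lambda=B$, Lemma~\ref{cutoff} gives $\|\mc L_\lambda^k\|_1\leq t^C2^{-k}$. So on this line
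\[
 f(\lambda):=\sum_{k\geq4}\frac{\Tr\mc L_\lambda^k}k=-\log\det(1-\mc L_\lambda)-\sum_{k=1}^3\frac{\Tr\mc L_\lambda^k}k
\]
converges and is $O(t^C)$. It extends holomorphically to the rectangle. The Borel--Carath\'eodory inequality, applied along a bounded chain of discs, gives
\[
 |f|\leq t^{C_1}\quad\text{on }[t,2t]+i[-\sigma,B].
\]
The exponent $C_1$ is independent of $K$, $K'$, $Q$ and $N$. We evaluate
\[
 I=\int_{t+iB}^{2t+iB}f(\lambda)G(\lambda)\varphi(\lambda)\,d\lambda
\]
in two ways. In horizontal strips, $|G|\leq C^n$ is bounded by a power of $t$. The function $\varphi$ is $O(t^{-\infty})$ at $\Rea\lambda\in\{t,2t\}$. So the vertical sides are negligible in the following contour shifts.

First move the contour to $\Ima\lambda=-\sigma$. For large $t$, the number $2\sigma-\gamma^\circ$ is at least $\sigma-\gamma/2>0$. Since $S_w^\circ\geq cn$, the sum in \eqref{Gbound} is $O(e^{-c_1n})$, with $c_1>0$ independent of $K$. The Cauchy--Schwarz inequality gives
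\[
 |I|\leq Ct^{C_1}\big(t^2e^{-c_1n}+t^{-Q}\big)^{1/2}+O(t^{-\infty}).
\]
We fix $K$ and $Q$ so large that $I=O(t^{-1})$.

Now insert the series for $f$ on $\Ima\lambda=B$. If $K'$ is large, the terms with $k>K'n$ contribute $O(t^{-1})$. Move each remaining term to the real axis. There, by Lemma~\ref{cutoff} and Proposition~\ref{expansion}(ii), the difference between $\Tr\mc L_\lambda^k$ and $\mc T_{k,N}(\lambda)$ is smaller than any prescribed power of $t$ once $N$ is large. For such $N$ we obtain $I=X+O(t^{-1})$.

Hence $X=O(t^{-1})$, which contradicts $|X|\geq c/n$.
\end{proof}

\section{Concluding remarks}\label{conclusion}

The proof of Theorem~\ref{main}(i) gives more than the absence of resonances. For every $\eps>0$ it shows that $\|\mc L_\lambda^{n+2}\|\leq\frac12$ for some $n=O(\log\Rea\lambda)$, provided that $-\gamma/2+\eps\leq\Ima\lambda\leq0$ and $\Rea\lambda$ is large. Together with Lemma~\ref{cutoff}, this bounds $(1-\mc L_\lambda)^{-1}$ by a power of $|\lambda|$ in that region.

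The perturbation enters only through one scale $r$ for each frequency $t$. This scale is smaller than every power of $1/\log t$, which limits the number of linked words. The amplitude at this scale is $t^{-o(1)}$, which makes all other words orthogonal. A family with finitely many parameters does not offer such scales. For this reason the argument does not apply to configurations of balls, nor to the original conjecture of Jakobson and Naud in constant curvature.

\end{document}
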